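\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\stat}[2]{\vskip2mm\textsc{#1}.--- \textit{#2}\vskip2mm}
\newcommand{\head}[1]{\vskip3mm\textbf{\textit{#1}}}

\begin{document}

\title{Almost everywhere convergence\\ of series with positive partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In 1954 Helson proved a conjecture of Steinhaus: \textit{a trigonometric series whose partial sums are all positive has coefficients tending to zero} \cite{hel}. Such a series is the Fourier series of a positive measure $\mu$, which may be singular (Katznelson 1965 \cite{kat}). Kahane extended both results to Walsh series \cite{kah}. These theorems do not say whether the series converges. We prove that it does almost everywhere, and under a much weaker one-sided hypothesis.

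\stat{Theorem I}{A trigonometric series or a Walsh series whose partial sums are all positive converges almost everywhere.}

\stat{Theorem II}{Put $\Phi(s)=s\,(\log\log(s+e^e))^5$. a) A real trigonometric or Walsh series converges almost everywhere if its partial sums satisfy
$$
S_n\ge -g\quad\hbox{a.e.}\qquad(n=0,1,2,\ldots)\leqno(1)
$$
for some $g\ge0$ with $\int\Phi(g)<\infty$. b) There is a trigonometric Fourier series which diverges almost everywhere although $\sup_n|S_n|$ belongs to weak $L^1$.}

Theorem I is the case $g=0$ of Theorem II a). The sum of the series is the density $\mu'$ of the absolutely continuous part of $\mu$. Thus a minorant in $L^p$ forces convergence when $p>1$, and does not when $p<1$. We do not decide the case where $g$ is merely integrable.

For a trigonometric series with positive partial sums, a theorem of Marcinkiewicz and Zygmund gives $\liminf S_n+\limsup S_n=2\mu'$ a.e.\ \cite[ch.~XIII]{zyg}. This settles the case of a singular $\mu$. In general it only shows that the $S_n$ are bounded a.e., and Marcinkiewicz constructed a Fourier series which diverges boundedly a.e.\ \cite[ch.~VIII]{zyg}. The convergence theorems for classes of functions, from Carleson and Hunt \cite{car,hun} to Antonov \cite{ant} and the $L\log L$ theorem announced in \cite{oai}, do not apply either. Indeed the partial sums of Katznelson's series are not uniformly integrable. So, given an Orlicz class smaller than $L^1$, some infinite convex combination of them lies outside that class, and it still has positive partial sums. For other work on these series see \cite{sha,bel}, and see \cite{ohr} for the history of Helson's theorem and of its quantitative forms. As far as we know, Theorem I is new for both systems.

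The proof bounds the number of large coefficients (Lemmas 1 and 2), applies this bound on each interval of a Calder\'on--Zygmund decomposition, and concludes with a form of Carleson's theorem which needs only such information (Lemma~3).

\vskip2mm

We treat trigonometric series first. Positive means $\ge0$. We write $\T=\R/\Z$, $e_\xi(x)=e^{2\pi i\xi x}$ and $S_n=\sum_{|k|\le n}c_ke_k$. Functions and measures on $\T$ are also regarded as periodic objects on $\R$. The Poisson kernel $P_t$ is the periodization of $t/\pi(t^2+x^2)$. For an integrable function or a finite measure $h$ on $\R$ we put
$$
\Sigma_\xi h=\int_{-\xi}^{\xi}\widehat h(\zeta)e_\zeta\,d\zeta,\qquad \Sigma^*h=\sup_{\xi>0}|\Sigma_\xi h|.
$$
In (1) we may and do suppose $g\ge1$. The Fej\'er means are also $\ge-g$, hence bounded in $L^1$, so the series is the Fourier series of a real measure $\mu\ge-g$. We put
$$
W=\mu+2g,\qquad u_t=W*P_t .
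$$
Then $|\mu|\le W$, $g\le W$ and $u_t\ge1$. The following known facts will be used.

\vskip2mm
\textbf{P1.}\ \ If $v_t$ is the Poisson integral of a positive measure, then
$$
v_t(y)\le(1+|x-y|/t)^2v_t(x),\qquad v_{t'}\le\max(t/t',t'/t)\,v_t .
$$
If $\rho$ is smooth with compact support and $R\ge1$, the kernel $k_R=\sum\rho(n/R)e_n$ satisfies $|k_R(x)|\le CR(1+R|x|)^{-10}\le CP_{1/R}(x)$ for $|x|\le\frac12$.

\vskip2mm
\textbf{P2.}\ \ A function $\Psi\in C^1[a,b]$ can be written on $[a,b]$ as $\int\sigma(\xi)e_\xi\,d\xi$, with $\|\sigma\|_1\le C(\sup|\Psi|+(b-a)\sup|\Psi'|)$.

\vskip2mm
\textbf{P3} (Riemann localization).\ \ If $c_n\to0$ and $\chi\in C_c^\infty(\R)$, then $\Sigma_\xi(\chi\mu)-\chi S_{[\xi]}\to0$ uniformly as $\xi\to\infty$. In fact the difference is at most $C\sum|c_n|(1+||n|-\xi|)^{-2}$.

\vskip2mm
\textbf{P4} (Carleson, Hunt).\ \ $\|\Sigma^*h\|_2\le C\|h\|_2$, and $\Sigma_\xi h\to h$ a.e.\ for $h\in L^2$. The same is true of Walsh partial sums (\cite{bil}, see also \cite{dem}).

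\vskip2mm
\textbf{P5} (Lacey and Thiele \cite{lt}).\ \ A tile is a product $p=I\times\omega$ of dyadic intervals with $|I||\omega|=1$. Let $\omega^-,\omega^+$ be the lower and upper halves of $\omega$, and let $c(\cdot)$ denote the centre of an interval. For a suitable Schwartz function $\phi$ with spectrum in $[-\frac1{10},\frac1{10}]$, and a set $\mathbf P$ of tiles, put
$$
\phi_p(x)=|I|^{-1/2}\phi\Big(\frac{x-c(I)}{|I|}\Big)e_{c(\omega^-)}(x),\qquad
A^{\mathbf P}_\xi h=\sum_{p\in\mathbf P,\ \xi\in\omega^+}\langle h,\phi_p\rangle\phi_p .
$$
For a Schwartz function $h$, the integral $\int_{-\infty}^\xi\widehat h(\zeta)e_\zeta\,d\zeta$ is, up to a constant factor, a pointwise limit of averages of functions $U^{-1}A_{\xi'}Uh$. Here all tiles are used, and $U$ is composed of a translation, a modulation and a dilation of ratio between $\frac12$ and $2$. Moreover, if
$$
\sum_{p\in\mathbf P,\ I\subset J,\ \xi\in\omega^+}|\langle h,\phi_p\rangle|^2\le\eps^2|J|\leqno(2)
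$$
for all $\xi$ and all dyadic $J$, and if $|F|\le2$, then
$$
\int_F\sup_\xi|A_\xi^{\mathbf P}h|\le C\eps\log(2+\|h\|_2/\eps).\leqno(3)
$$
Let us recall how (3) follows from the three propositions of \cite[\S3]{lt}. Take $\mathbf P$ finite, $E\subset F$, and a measurable function $\xi(x)$. The mass and energy propositions split $\mathbf P$ into families $\mathbf P_k$ $(k\in\Z)$. Each $\mathbf P_k$ has energy at most $\min(\eps,2^{-k}\|h\|_2)$ and mass at most $C\min(1,4^{-k})$, and is a union of trees whose top intervals have total length at most $C4^k$. By the tree estimate, a tree contributes to $|\int_EA^{\mathbf P}_{\xi(x)}h(x)\,dx|$ at most $C$ times the product of its energy, its mass and the length of its top interval. The total is at most $C\sum_k\min(\eps,2^{-k}\|h\|_2)\min(4^k,1)$, which gives (3).

\stat{Lemma 1}{Let $f$ be a trigonometric polynomial and $G>0$ a continuous function on $\T$ such that $|\sum_{a\le n\le b}\widehat f(n)e_n|\le G$ for all $a,b$. Let $T$ be a trigonometric polynomial with spectrum in an interval of length $R\ge1$, and put $\gamma=G*P_{1/R}$, $\tau=(|T|^2*P_{1/R})^{1/2}$. Then, for $0<\theta\le\frac14$,
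$$
\Big|\int f\,\overline T\,\big(1-(\gamma/G)^\theta\big)\Big|\le C\theta\int(G+\gamma)\,\tau .\leqno(4)
$$}

\textbf{\textit{Proof}}. For real $\xi$ and $a<b$, with $\ell=b-a$, we have
$$
\Big|\int_a^bf\,e_{-\xi}\Big|\le C\ell\,(G(a)+G(b)).\leqno(5)
$$
Indeed, the frequencies with $|n-\xi|\le1/\ell$ contribute
$$
\ell\, e_{-\xi}(a)\sum\widehat f(n)e_n(a)\,\kappa((n-\xi)\ell),\qquad \kappa(s)=\frac{e^{2\pi is}-1}{2\pi is},
$$
and $\kappa$ has bounded variation on $[-1,1]$. The other frequencies contribute $\sum\widehat f(n)(e_{n-\xi}(b)-e_{n-\xi}(a))/2\pi i(n-\xi)$, where the weights $1/(n-\xi)$ are monotone on each side of $\xi$ and bounded by $\ell$. Abel summation gives (5).

Write $T=e_{n_0}T_0$, with the spectrum of $T_0$ in $[0,R]$. By P1,
$$
|T_0|+|T_0'|/R\le C\,|T|*P_{1/R}\le C\tau,
$$
and $\gamma$, $\tau$ vary by a bounded factor on any interval of length $1/R$. The mean of $G$ on such an interval is at most $C\gamma$ there. Hence there is $C_0\ge1$ such that, for $\Lambda\ge C_0$, all the components $(a,b)$ of the open set $\{G>\Lambda\gamma\}$ have length at most $1/R$. At their endpoints $G=\Lambda\gamma$. Applying (5) and P2 on each component, we get
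$$
\Big|\int_{G>\Lambda\gamma}f\,\overline T\Big|\le C\Lambda\int_{G>\Lambda\gamma}\gamma\,\tau\qquad(\Lambda\ge C_0).\leqno(6)
$$
Now put $z=G/\gamma$ and write
$$
1-z^{-\theta}=\big(1-\min(z,C_0)^{-\theta}\big)+\theta\int_{C_0}^\infty\Lambda^{-1-\theta}\,1_{z>\Lambda}\,d\Lambda .
$$
The modulus of the first term, multiplied by $|f|\le G$, is at most $\theta G\log C_0$ where $z\ge1$, and at most $\gamma(z^{1-\theta}-z)\le\theta\gamma$ where $z<1$. By (6), the second term contributes at most $C\theta\int\gamma\tau z=C\theta\int G\tau$. This proves (4).

\stat{Lemma 2}{Suppose that (1) holds with $|c_0|+\int\Phi(g)\le B$, and let $\nu(\eps)$ be the number of $n$ such that $|c_n|\ge\eps$. Then
$$
\log(2+\nu(\eps))\le C\,\eps^{-1}\Big(\log\frac1\eps\Big)^{-3/2}\qquad(0<\eps\le\tfrac12),
$$
where $C$ depends only on $B$.}

\textbf{\textit{Proof}}. Constants may depend on $B$, and we may suppose $\eps$ small. Since the series is real, it is enough to count the $n\ge1$.

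1) \textit{Pointwise domination.} For $n\ge1$ let $K$ be the convolution of $P_{1/n}$ with the Fej\'er kernel of degree $n$. It is a polynomial of degree at most $n$, comparable to $P_{1/n}$. As $|S_n|\le S_n+2g$,
$$
|S_n|*P_{1/n}\le C(S_n+2g)*K=C\,W*K\le Cu_{1/n}.
$$
Let $N$ be a power of $2$, and $\rho$ a smooth function supported in $(\frac12,4)$ and equal to $1$ on $[1,2]$. Put $f=f_N=\mu*k_N$. Its nonzero partial sums are of the form $S_n*k_N$ with $N/2\le n\le4N$. By P1, $f$ satisfies the hypothesis of Lemma~1 with $G=G_N=Cu_{1/N}$. We have $G\ge1$ and $\int G\le C$.

2) \textit{Few blocks $[N,2N)$ contain a large coefficient.} We claim that
$$
\sum_N\int|f_N|^2G_N^{-1-2\theta}\le C/\theta\qquad(0<\theta\le\tfrac14).\leqno(7)
$$
Let $U_t=\mu*P_t$. For $1/N\le t\le2/N$ we have $f_N=(t\partial_xU_t)*k$, where $|k(x)|\le CN(1+N|x|)^{-10}$. By the Schwarz inequality and P1, the term of index $N$ in (7) is at most $Ct^2\int|\partial_xU_t|^2u_t^{-1-2\theta}dx$. Average this with respect to $dt/t$ and sum over $N$. Since $U_t=u_t-2g*P_t$ and $1\le g*P_t\le u_t$, it is enough to prove
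$$
\int_0^\infty\!\!\int_\T|\nabla v|^2v^{-1-2\theta}\,t\,dx\,dt\le C/\theta
$$
for the harmonic functions $v=u_t$ and $v=g*P_t$. The function $\varphi(t)=\int v^{1-2\theta}dx$ lies between $0$ and $C$, and
$$
\varphi''(t)=-2\theta(1-2\theta)\int|\nabla v|^2v^{-1-2\theta}dx .
$$
So $\varphi$ is concave and $\int_0^\infty t|\varphi''|\,dt\le C$. This proves (7).

Suppose $|c_n|\ge\eps$ for some $n\in[N,2N)$. Apply Lemma 1 with $T=e_n$, $R=1$ and $\theta=c\eps$, $c$ small. Then $\gamma\le C$ and $\tau=1$, so
$$
\eps/2\le C\int|f|G^{-\theta}\le C\Big(\int|f|^2G^{-1-2\theta}\Big)^{1/2}.
$$
By (7), this happens for at most $C\eps^{-3}$ values of $N$.

3) \textit{The large coefficients in one block.} Fix $N$, and let $A$ be the set of $n\in[N,2N)$ with $|c_n|\ge\eps$. Paley's inequality \cite[ch.~XII]{zyg} states that $\sum_j\max_{2^j\le n<2^{j+1}}|\widehat h(n)|^2\le C\|h\|_1^2$ for $h\in H^1$. The two parts of $f$ with frequencies to the right and to the left of an integer $\xi$ are bounded by $G$. Therefore
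$$
A\hbox{ meets at most }C\eps^{-2}\hbox{ of the sets }\{2^j\le|n-\xi|<2^{j+1}\}.\leqno(8)
$$
Let $L\ge1$ be an integer, and define $\eta_L$ by
$$
\eta_L^2=\sup_{\#E=L}\ \frac1L\sum_{n\in E}|\widehat W(n)| .
$$
Cut $A$ into $m$ groups $A_i$ of $L$ consecutive elements, leaving out fewer than $L$ elements. We shall prove, when $m\ge1$, that
$$
\eps\le C(m\eps^2)^{-\theta}+C\theta\,\eta_L\qquad(0<\theta\le\tfrac14).\leqno(9)
$$

Put $a_i=\min A_i$, $R_i=\max A_i-a_i+1$ and $T_i=L^{-1}\sum_{n\in A_i}(c_n/|c_n|)e_n$. Then $|T_i|\le1$ and $\int f\overline{T_i}\ge\eps$. Let $\gamma_i,\tau_i$ be as in Lemma 1, with $R=R_i$. Since $|\widehat G|$ and $|\widehat\gamma_i|$ are at most $C|\widehat W|$,
$$
\Big(\int(G+\gamma_i)\tau_i\Big)^2\le C\int(G+\gamma_i)\tau_i^2\le\frac C{L^2}\sum_{n,n'\in A_i}|\widehat W(n-n')|\le C\eta_L^2 .
$$
By P1, $|\gamma_i^\theta(y)-\gamma_i^\theta(x)|\le2\theta R_i|x-y|\,\gamma_i^\theta(x)$. So if $q_i=\gamma_i^\theta*k_{R_i}$, where now $\rho(0)=1$ and $\rho$ is supported in $[-1,1]$, then $q_i$ is a polynomial of degree at most $R_i$ and $|q_i-\gamma_i^\theta|\le C\theta\gamma_i^\theta$. Put $h=fG^{-\theta}$. We have $|h|\gamma_i^\theta\le G+\gamma_i$, so Lemma 1 gives
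$$
\eps\le\Big|\int h\,q_i\overline{T_i}\Big|+C\theta\,\eta_L .\leqno(10)
$$
With $p=1/(1-\theta)$ we have $\|h\|_p\le C$ and $\|q_iT_i\|_{1/\theta}\le C$, because $\int G=\int\gamma_i\le C$.

Let $V_i$ be the kernel with $\widehat V_i(n)=\rho((n-a_i)/R_i)$, where this time $0\le\rho\le1$, $\rho=1$ on $[-1,2]$ and $\rho=0$ outside $[-2,3]$. Then $\|V_i\|_1\le C$, and $h$ can be replaced by $h*V_i$ in (10). We claim that an integer $\xi$ belongs to the spectra of at most $C\eps^{-2}$ of the $V_i$. If it belongs to that of $V_i$, the interval $[a_i,a_i+R_i)$ lies within distance $3R_i$ of $\xi$. These intervals are disjoint, so there are at most $C$ such $i$ with $2^j\le R_i<2^{j+1}$. If $R_i\ge2$, then $A_i$ has a point whose distance from $\xi$ is between $R_i/4$ and $3R_i$. By (8), at most $C\eps^{-2}$ values of $j$ occur, and the claim follows.

The map $h\mapsto(h*V_i)_i$ therefore has norm at most $C$ from $L^1$ to $\ell^\infty(L^1)$, and at most $C/\eps$ from $L^2$ to $\ell^2(L^2)$. By complex interpolation, its norm from $L^p$ to $\ell^{1/\theta}(L^p)$ is at most $C\eps^{-2\theta}$. So $\|h*V_i\|_p\le C(m\eps^2)^{-\theta}$ for some $i$, and (9) follows from (10) and H\"older's inequality.

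4) \textit{Conclusion.} Let $\eta\ge\max(\eta_L,\eps)$, and take $\theta=c\eps/\eta$ in (9), with $c$ small. We get $\log m\le C(\eta/\eps)\log(1/\eps)$. Together with step 2, this gives
$$
\log(2+\nu(\eps))\le\log L+C\,\frac\eta\eps\log\frac1\eps .\leqno(11)
$$
We use (11) twice. With $L=1$ and $\eta=C$ it gives $\log(2+\nu(\eps))\le C\eps^{-2}$. Hence, for large $L$, at most $\sqrt L$ of the $|c_n|$ exceed $C(\log L)^{-1/2}$. As $|c_n|\le C$, the mean of any $L$ of them is at most $C(\log L)^{-1/2}$. Next cut $g$ at the height $L^{1/4}$. The lower part has $L^2$ norm at most $L^{1/4}$, and the upper part has $L^1$ norm at most $C(\log\log L)^{-5}$. So the mean of any $L$ of the $|\widehat g(n)|$ is at most $L^{-1/4}+C(\log\log L)^{-5}$. Since $W=\mu+2g$, we obtain
$$
\eta_L^2\le C(\log\log L)^{-5}.
$$
Now (11), with $L=[\exp(\eps^{-1/2})]$ and $\eta=C(\log(1/\eps))^{-5/2}$, proves the lemma.

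\stat{Lemma 3}{Let $F\subset[0,1]$ be compact and $d(y)=\dist(y,F)$. Consider finitely many open intervals $Q$, with bounded overlap, such that $|Q|\le1$ and $|Q|\le d(y)\le C|Q|$ for $y\in Q$. Let $h=\sum h_Q$, where $h_Q\in C^\infty_c(Q)$ and $|\widehat h_Q|\le\eps|Q|$ on $\R$. Then
$$
\int_F\Sigma^*h\le C\eps\log(2+\|h\|_2/\eps).
$$}

\textbf{\textit{Proof}}. The hypotheses are preserved, up to constants, by the operators $U$ of P5. By Fatou's lemma it is enough to prove (3) for the set of all tiles. By P2,
$$
\Big|\int h_Q\,e_{-\xi}\Psi\Big|\le C\eps|Q|\big(\sup_Q|\Psi|+|Q|\sup_Q|\Psi'|\big).\leqno(12)
$$
For a dyadic interval $I$ put
$$
\delta_I=1+\frac{\dist(I,F)}{|I|},\qquad w_I(y)=\Big(1+\frac{\dist(y,I)}{|I|}\Big)^{-10},\qquad a_I=\frac1{|I|^2}\int_\R d\,w_I .
$$
Since $d(y)\le\delta_I|I|+\dist(y,I)$, we have $a_I\le C\delta_I$. Since also $|Q|\le d$ on $Q$, we have $\sup_Qw_I\le C\delta_I^{10}\inf_Qw_I$.

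Let $p=I\times\omega$ and $\xi\in\omega$. The function $\Psi=e_\xi\overline{\phi_p}$ satisfies $|\Psi|+|I||\Psi'|\le C|I|^{-1/2}w_I^2$. Put
$$
h^\xi=e_\xi\sum_Q|Q|^{-1}\widehat h_Q(\xi)\,1_Q,\qquad\hbox{so that}\quad|h^\xi|\le C\eps .
$$
Applying (12) to $\Psi$ minus its mean on $Q$, we get
$$
|\langle h-h^\xi,\phi_p\rangle|\le C\eps|I|^{-3/2}\sum_Q|Q|^2\sup_Qw_I\le C\eps|I|^{1/2}\delta_I^{10}a_I .\leqno(13)
$$
We divide the tiles into three classes. For given $I$ and $\xi$, at most one tile has $\xi\in\omega^+$.

1) $|I|\ge1$. As $\sum|Q|\le C$, (12) gives $|\langle h,\phi_p\rangle|\le C\eps|I|^{-1/2}$. These tiles contribute at most $C\eps\sum_I|I|^{-1}w_I\le C\eps$ to $|A_\xi h|$.

2) $|I|<1$ and $\delta_I>2$. By (13), $|\langle h,\phi_p\rangle|\le C\eps|I|^{1/2}\delta_I^{11}$. Also $\int_Fw_I^2\le C|I|\delta_I^{-19}$. So these tiles contribute at most $C\eps\sum_I|I|\delta_I^{-8}$ to the integral in (3). For $y\in I$ we have $|I|<d(y)\le\delta_I|I|$, so
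$$
\sum_I|I|\delta_I^{-8}=\int\sum_{I\ni y}\delta_I^{-8}\,dy\le C\int(1+d(y))^{-8}dy\le C .
$$

3) $|I|<1$ and $\delta_I\le2$. We check (2), with $C\eps$ in place of $\eps$. Fix $\xi$ and $J$. The $\phi_p$ with $\xi\in\omega^+$ satisfy Bessel's inequality up to a constant, since those of different scales have disjoint spectra. This gives (2) for $h^\xi1_{3J}$. The rest of $h^\xi$ has coefficients at most $C\eps|I|^{3/2}/|J|$, so it satisfies (2) as well. For $h-h^\xi$ we use (13) and $a_I\le C$. It remains to show that $\sum|I|a_I\le C|J|$, the sum being over $I\subset J$ with $\delta_I\le2$. For each dyadic length $t\le|J|$, these $I$ satisfy
$$
\sum_{|I|=t}w_I(y)\le C\Big(1+\frac{d(y)}t\Big)^{-4}\Big(1+\frac{\dist(y,J)}{|J|}\Big)^{-4}.
$$
Multiply by $d(y)/t$, sum over $t$ and integrate in $y$. The result is at most $C|J|$. Thus P5 applies to this class, and the lemma is proved.

\head{Proof of Theorems I and II a) for trigonometric series}.

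\vskip1mm
By Lemma 2, $c_n\to0$. For $\lambda\ge1$, let $F$ be the compact set of those $x\in[0,1]$ such that
$$
|\mu|(I)+\int_I\Phi(g)\le\lambda|I|\quad\hbox{for every open interval }I\ni x .\leqno(14)
$$
By the Hardy--Littlewood theorem, $|F|\to1$ as $\lambda\to\infty$. So we fix $\lambda$ with $F\neq\emptyset$ and prove convergence a.e.\ on $F$. From now on constants may depend on $\lambda$.

Take a Whitney covering of $\R\setminus F$ by open intervals $Q$ with bounded overlap, such that $|Q|\le d(y)\le C|Q|$ on $Q$. Take with it a partition of unity $\psi_Q\ge0$, where $\psi_Q$ is supported in the middle half of $Q$ and $|\psi_Q^{(k)}|\le C_k|Q|^{-k}$. Let $\mathcal Q$ be the family of the $Q$ with $|Q|\le1$. Then $\sum_{\mathcal Q}|Q|\le C$, and
$$
\chi=1_F+\sum_{Q\in\mathcal Q}\psi_Q
$$
is smooth, compactly supported, and equal to $1$ on $F$.

The main observation is that hypothesis (1) is inherited by each $\psi_Q\mu$. Fix $Q\in\mathcal Q$, of length $\ell$, and expand $\psi_Q\mu$ in a Fourier series of period $\ell$, with coefficients $\beta_Q(k)=\ell^{-1}\int\psi_Q\,e_{-k/\ell}\,d\mu$. With $\xi=(n+\frac12)/\ell$, the $n$-th partial sum of this series at $x\in Q$ is
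$$
\int_\R\sin2\pi\xi(x-y)\,\frac{\psi_Q(y)}{\ell\sin(\pi(x-y)/\ell)}\,d\mu(y).
$$
Let $\varphi$ be an even Schwartz function with $\varphi(0)=1$, whose Fourier transform is positive and supported in $[-\frac12,\frac12]$. Comparing Fourier coefficients, we find
$$
\int_\R\sin2\pi\xi(x-y)\,\frac{\varphi((x-y)/\ell)}{\pi(x-y)}\,d\mu(y)=\int\widehat\varphi(\zeta)\,S_{[\xi+\zeta/\ell]}(x)\,d\zeta\ge-g(x).
$$
For $x\in Q$ and $y$ in the support of $\psi_Q$ we have $|x-y|\le\frac34\ell$. As the singularities at $y=x$ cancel,
$$
\Big|\frac{\psi_Q(y)}{\ell\sin(\pi(x-y)/\ell)}-\psi_Q(x)\frac{\varphi((x-y)/\ell)}{\pi(x-y)}\Big|\le\frac{C\ell}{\ell^2+(x-y)^2}.
$$
By (14), the integral of the right side against $|\mu|$ is at most $C$. So the partial sums of the local series are $\ge-g-C$ on $Q$. By (14) again, $|\beta_Q(k)|\le C$, and the mean of $\Phi(g+C)$ on $Q$ is at most $C$. Lemma 2 thus applies, after a change of scale, with the same $B$ for all $Q$. Put
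$$
E_{Q,1}=\{k:|\beta_Q(k)|\ge\tfrac12\},\qquad E_{Q,j}=\{k:2^{-j}\le|\beta_Q(k)|<2^{1-j}\}\quad(j\ge2).
$$
There are numbers $\nu_j$, independent of $Q$, with $\#E_{Q,j}\le\nu_j$ and
$$
\sum_j2^{-j}\log(2+\nu_j)\le C\sum_jj^{-3/2}<\infty .\leqno(15)
$$

Let $\widetilde\psi_Q\in C_c^\infty(Q)$ be equal to $1$ on the middle half of $Q$, with the same bounds as $\psi_Q$. Put
$$
h_{Q,j}=\widetilde\psi_Q\sum_{k\in E_{Q,j}}\beta_Q(k)\,e_{k/\ell}.
$$
Then $\Sigma_\xi(\psi_Q\mu)=\sum_j\Sigma_\xi h_{Q,j}$ at every point, and
$$
|\widehat h_{Q,j}|\le C2^{-j}|Q|,\qquad\|h_{Q,j}\|_2^2\le C4^{-j}\nu_j|Q| .
$$
Let $\mathcal Q'\subset\mathcal Q$, $b=\sum_{\mathcal Q'}\psi_Q\mu$ and $\delta=\sum_{\mathcal Q'}|Q|$. If $\mathcal Q'$ is finite, we apply both P4 and Lemma 3 to each of the functions $\sum_{\mathcal Q'}h_{Q,j}$, and obtain
$$
\int_F\Sigma^*b\le C\sum_j2^{-j}\min\big(\sqrt{\delta\nu_j},\ \log(2+\nu_j)\big).\leqno(16)
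$$
By Fatou's lemma, (16) holds for infinite $\mathcal Q'$ too. By (15) and dominated convergence, its right side tends to $0$ with $\delta$.

Now take for $\mathcal Q'$ the complement of a finite family, and write
$$
\chi\mu=1_F\mu+\sum_{\mathcal Q\setminus\mathcal Q'}\psi_Q\mu+b .
$$
By (14), $1_F\mu$ is the bounded function $1_F\mu'$, so $\Sigma_\xi(1_F\mu)\to\mu'$ a.e.\ on $F$ by P4. By P3, $\Sigma_\xi(\psi_Q\mu)\to0$ and $\Sigma_\xi(\chi\mu)-S_{[\xi]}\to0$ on $F$. Hence
$$
\int_F\limsup_n|S_n-\mu'|\le\int_F\Sigma^*b .
$$
Since $\delta$ can be made as small as we wish, $S_n\to\mu'$ a.e.\ on $F$.

\vskip2mm
\textbf{Remark.}\ \ The pointwise domination in step 1 of Lemma 2 is the trigonometric counterpart of the inequality on which Kahane's proof rests \cite[(2)]{kah}. The use of Paley's inequality to count large coefficients follows Fournier \cite{fou}. Local Fourier expansions on the exceptional intervals go back to Carleson and Hunt, and \cite{not} gives a modern form. The first use of (11) alone, which gives $\log\nu(\eps)\le C\eps^{-1}\log(1/\eps)$, would not be enough for (15). The gain comes from the second use, which exploits the fact that the majorant $W$ is built from $\mu$ itself. Any exponent larger than $4$ would do in the definition of $\Phi$.

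Theorem II a) also has a local consequence. \textit{If $c_n\to0$ and $\inf_nS_n(x)>-\infty$ at every point $x$, the series converges almost everywhere on a dense open set.} By Baire's theorem, every interval contains an interval $J$ on which the $S_n$ are uniformly bounded below. If $\chi\ge0$ is smooth and supported in $J$, the formal product of the series by $\chi$ has partial sums $\chi S_n+o(1)$, uniformly \cite[ch.~IX]{zyg}. The theorem applies to this product.

\head{Proof of Theorems I and II a) for Walsh series}.

\vskip1mm
We use the notation of \cite{kah}. The Walsh functions $w_n$, in Paley's order, are the characters of the group $\D$ with coordinates $r_1,r_2,\ldots$, and $S_n=\sum_{j<n}c_jw_j$. Let $\mathbb E_k$ be the conditional expectation with respect to $r_1,\ldots,r_k$, whose atoms are said to be of generation $k$. The martingale $M_k=S_{2^k}$ satisfies $M_k\ge-\mathbb E_kg$, so the series is that of a measure $\mu\ge-g$. Put $W=\mu+2g$ and $u_k=M_k+2\mathbb E_kg$. We first establish Lemma 2, following the same four steps.

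1) For $2^k\le n\le2^{k+1}$ we have $|S_n|\le2\mathbb E_k|S_n|\le2u_k$. So every sum of consecutive terms of $f=M_{k+1}-M_k$ is bounded by $G=4u_k$. By the lemma of \cite{kah}, $w_n\mathbb E_j(fw_n)$ is such a sum, taken over the dyadic interval of length $2^j$ which contains $n$. Thus
$$
|\mathbb E_j(fw_n)|\le G\qquad\hbox{for all }j,n .\leqno(17)
$$
Let $T$ have its spectrum in a dyadic interval of length $2^s$, and put $\gamma=\mathbb E_sG$, $\tau=|T|$. For $\Lambda\ge1$, a maximal atom $I$ contained in $\{G>\Lambda\gamma\}$ has generation $j+1>s$. On its parent $I'$, the function $\gamma$ is constant, $T$ is a constant multiple of a Walsh function, and $G\le\Lambda\gamma$ at some point. By (17), $|\int_{I'}fw_n|\le\Lambda\gamma|I'|$ for all $n$. Since $1_I=\frac12(1\pm r_{j+1})1_{I'}$, we get $|\int_If\overline T|\le2\Lambda\int_I\gamma\tau$. This is (6), and (4) follows as before.

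2) For $|x|\le v$ and $\alpha=1-2\theta$, the binomial series gives
$$
\tfrac12\big((v+x)^\alpha+(v-x)^\alpha\big)\le v^\alpha-\theta\alpha\,x^2v^{\alpha-2}.
$$
Apply this to the increments of the martingales $u_k$ and $\mathbb E_kg$, integrate, and sum over $k$. We obtain (7). So at most $C\eps^{-3}$ blocks contain a coefficient of modulus at least $\eps$.

3) Let $A$ be the set of the indices of such coefficients in one block. For fixed $n$, (17) and Davis's inequality between the square function and the maximal function \cite{dav} give $\sum_j\|(\mathbb E_{j+1}-\mathbb E_j)(fw_n)\|_1^2\le C$. So $A$ meets at most $C\eps^{-2}$ of the siblings of the dyadic intervals which contain $n$.

Suppose $\#A\ge L$, and let $\omega_1,\ldots,\omega_m$ be the minimal dyadic intervals containing at least $L$ points of $A$. They are disjoint, and each contains fewer than $2L$ points of $A$. Any other point of $A$ lies in an interval which contains fewer than $L$ points of $A$ and is the sibling of an interval containing some $\omega_i$. Therefore $\#A\le C\eps^{-2}Lm$. Choose $A_i\subset A\cap\omega_i$ with $L$ elements, and define $T_i$ as before, with $\gamma_i,\tau_i$ as in step 1. Now $\gamma_i^\theta T_i$ already has its spectrum in $\omega_i$. So we take $q_i=\gamma_i^\theta$, and for $V_i$ the kernel of the projection onto $\omega_i$. These kernels have $L^1$ norm $1$ and disjoint spectra, and (9) follows as before.

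4) This step is unchanged, so Lemma 2 holds for Walsh series.

\vskip1mm
For large $\lambda$, let $Q$ run over the maximal atoms for which $|\mu|(Q)+\int_Q\Phi(g)>\lambda|Q|$, and let $F$ be the complement of their union. Then $|F|\ge1-C/\lambda$, the measure $1_F\mu$ has a bounded density, and $|\mu|(Q)+\int_Q\Phi(g)\le2\lambda|Q|$. If $Q$ has generation $s$, put $\beta_Q(k)=|Q|^{-1}\int_Qw_{k2^s}\,d\mu$. On $Q$,
$$
\sum_{k<n}\beta_Q(k)w_{k2^s}=S_{n2^s}\ge-g .
$$
So Lemma 2 applies uniformly in $Q$, and (15) holds. Outside $Q$, the $n$-th partial sum of $1_Q\mu$ is bounded by $|\beta_Q([n2^{-s}])|$, which tends to $0$. This replaces P3. The functions $h_{Q,j}=1_Q\sum_{k\in E_{Q,j}}\beta_Q(k)w_{k2^s}$ satisfy the same two bounds as before.

It remains to obtain the conclusion of Lemma 3 for a finite sum $h=\sum h_Q$, with $h_Q$ supported in $Q$ and $|\widehat h_Q|\le\eps|Q|$. The $n$-th partial sum of $h$ is $\sum_{n\in\omega^+}\langle h,\phi_p\rangle\phi_p$, where $p=I\times\omega$ runs over the bitiles ($|I||\omega|=2$) and $\phi_p=|I|^{-1/2}1_Iw_{\min\omega}$. On $F$ only the bitiles with $I\cap F\ne\emptyset$ contribute. Such an $I$ contains every $Q$ that it meets, so $|\int_Ihw_n|\le\eps|I|$ for all $n$. In the terminology of \cite{dem}, these bitiles form a convex collection of size at most $C\eps$. The size lemma, the mass lemma and the tree estimate of \cite[\S\S3--5]{dem} are the Walsh forms of the three propositions recalled in P5, with size in place of energy. They give (3) by the same summation. Hence (16) holds, and the proof ends as in the trigonometric case.

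\head{Proof of Theorem II b)}.

\vskip1mm
This is the classical construction of Kolmogorov and Marcinkiewicz, in which we keep track of the majorant. Given $n\ge3$, choose $x_1,\ldots,x_n$ with $|x_i-i/n|<1/(4n)$ and with $1,x_1,\ldots,x_n$ rationally independent. Put
$$
\sigma=\frac1{n\log n}\sum_i\delta_{x_i},\qquad H(x)=\frac1{n\log n}\sum_i\frac1{|\sin\pi(x-x_i)|}.
$$
Then $H\ge c>0$, and $|\{H>C+s\}|\le C/(s\log n)$ for $s>0$. Every sum of consecutive terms of the Fourier series of $\sigma$ is bounded by $H$. For almost every $x$ the numbers $1,x-x_1,\ldots,x-x_n$ are rationally independent, and then $\sup_kS_k\sigma(x)=H(x)$ by Kronecker's theorem. Choose $K$ such that $\max_{k\le K}S_k\sigma>c/2$ outside a set of measure $1/\log n$. The de la Vall\'ee Poussin mean $p=K^{-1}\sum_{K\le l<2K}S_l\sigma$ satisfies $\|p\|_1\le3/\log n$ and $S_kp=S_k\sigma$ for $k\le K$. Its sums of consecutive terms are also bounded by $H$.

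Let $p_j,H_j,K_j$ correspond to integers $n_j$ with $\log n_j\ge2^j$. Take $N_j$ increasing so fast that the intervals $[N_j-2K_j,N_j+2K_j]$ are disjoint and lie in $[1,\infty)$. The function
$$
\sum_jp_j(x)\cos2\pi N_jx
$$
is integrable. Its partial sums $S_n$ are bounded by $\sum|p_j|+\sup_jH_j$, which belongs to weak $L^1$. For $k\le K_j$,
$$
S_{N_j+k}(x)-S_{N_j-k-1}(x)=S_kp_j(x)\cos2\pi N_jx .
$$
For almost every $x$, we have $\max_{k\le K_j}S_kp_j(x)>c/2$ for all large $j$ by the Borel--Cantelli lemma, and $\limsup_j\cos^22\pi N_jx\ge\frac12$ by the Riemann--Lebesgue lemma. So the series diverges almost everywhere.

\end{document}
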